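# Dirichlet form and global Markov property for the $\Phi^4_3$ field on $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the infinite volume $\Phi^4_3$ field has the global Markov property, for every coupling constant and every mass above the critical one. We also show that its time-zero fields are cyclic, and that its Hamiltonian is the operator associated with the closure of the classical gradient form of the time-zero measure. In particular this form is closable, and the time-zero measure determines the theory.

**Mathematics Subject Classification:** 81T08, 60G60, 31C25

**Keywords:** $\Phi^4_3$ model, Dirichlet form, global Markov property, time-zero fields, correlation inequalities

## 1 Introduction

The Euclidean $\Phi^4_3$ field is the probability measure on distributions that corresponds to the formal expression
$$\mu(d\phi)\propto\exp\Big(-\int_{\mathbb R^3}\Big[\tfrac12|\nabla\phi|^2+\tfrac12(m^2-\infty)\phi^2+\tfrac\lambda4\phi^4\Big]dx\Big)\prod_x d\phi(x).\tag{1.1}$$
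Constructions in infinite volume were given in [FO76, MS76, BFS83, GH21]. They yield reflection positivity, and hence a Hilbert space and a Hamiltonian $H$.

Because the action is local, two stronger statements are expected. The first is the Markov property, on which Nelson [Nel73] based Euclidean field theory. It is called global when it holds for unbounded regions such as half-spaces. The second is the canonical formalism of Araki [Ara60]. It says that the Hilbert space is $L^2(\nu)$, where $\nu$ is the law of the time-zero field, and that $H$ is the operator of the form $\frac12\int\|DF\|^2d\nu$.

In two dimensions the global Markov property was obtained for weak trigonometric interactions in [AH79], for exponential interactions in [Zeg84], and for weakly coupled $\Phi^4_2$ in [AHZ89]. The Dirichlet form of the time-zero measure was introduced in [AH77] and shown to agree with the form of $H$ on cylinder functions. Equality of the two operators needs more, namely that cylinder functions are a form core for $H$; see [AMR15] for a survey.

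In three dimensions the closest result is due to Barashkov and Gunaratnam [BG25]. They prove Segal's axioms and a Markov property on tori and cylinders, where the cross-section is compact. As far as we know, both statements were open on $\mathbb R^3$ for every $\lambda>0$.

This paper proves both of them above the critical mass. The strategy comes from the work of R. Zhu and X. Zhu [ZZ17] on stochastic quantization. They begin with a reversible process and take the Dirichlet form that it generates. They compute this form on cylinder functions from the martingale parts of the coordinates, so that closability becomes a consequence and no integration by parts formula is needed.

We follow that route with the Euclidean coordinate $x_0$ as time. Here no stochastic equation supplies the Markov property or the martingales, and we must also determine the domain of the form. The main new tool is a Lipschitz bound for conditional expectations that holds uniformly in the boundary data and in the lattice spacing.

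Let $\varepsilon=2^{-n}$ and $\mathbb L=\varepsilon\mathbb Z^3$. Let $\mu_\varepsilon$ be an infinite volume limit of the periodic lattice measures with action
$$\varepsilon^3\sum_x\Big[\tfrac12|\nabla_\varepsilon\phi(x)|^2+\tfrac12a_\varepsilon\phi(x)^2+\tfrac\lambda4\phi(x)^4\Big],\qquad\lambda>0,$$
and put $G(x)=\mu_\varepsilon(\phi(0)\phi(x))$. We use only two properties of the sequence $a_\varepsilon$.

**(H1)** The susceptibility $\chi_\varepsilon=\varepsilon^3\sum_xG(x)$ is bounded in $\varepsilon$.

**(H2)** There is a translation invariant coupling of $\phi\sim\mu_\varepsilon$ with a lattice free field $\psi$ of fixed positive mass, such that $\zeta=\phi-\psi$ satisfies
$$E\zeta(0)^2\le C,\qquad E(\zeta(x)-\zeta(0))^2\le C|x|^{1/2}.$$

With the usual counterterms, (H2) holds for all $\lambda$ and $m^2$, and (H1) holds for all $m^2>m_c^2(\lambda)$, where $m_c^2(\lambda)<\infty$. These are known results, recalled in Appendix B. From now on (H1) and (H2) are assumed, and $\mu$ is any weak limit point of $(\mu_\varepsilon)$ on $\mathcal S'(\mathbb R^3)$.

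For open $U$ let $\mathcal F(U)$ be the completed $\sigma$-algebra generated by $\phi(f)$, $f\in C_c^\infty(U)$. For closed $A$ let $\mathcal F_+(A)=\bigcap_{r>0}\mathcal F(A^r)$, where $A^r$ is the open $r$-neighbourhood of $A$.

**Theorem 1.1** Let $O\subset\mathbb R^3$ be open, bounded or not. For every bounded $\mathcal F(O)$-measurable $F$,
$$\mu\big(F\mid\mathcal F_+(O^c)\big)=\mu\big(F\mid\mathcal F_+(\partial O)\big).$$

For a half-space no thickening of the boundary is needed. Write $x=(x_0,\mathbf x)$. The sharp-time fields $X_t(g)=\phi(\delta_t\otimes g)$, $g\in C_c^\infty(\mathbb R^2)$, exist in $L^2(\mu)$ (see Section 3). Let $\nu$ be the law of $X_0$.

**Theorem 1.2** $(X_t)_{t\in\mathbb R}$ is a stationary reversible Markov process. Its semigroup $P_t$ on $L^2(\nu)$ is associated with a Dirichlet form $(\mathcal E,D(\mathcal E))$. The Osterwalder–Schrader Hilbert space of $\mu$ is $L^2(\nu)$, and $e^{-tH}=P_t$. In particular the time-zero fields are cyclic.

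Let $\mathcal FC_b^\infty$ be the set of functions $F=f(X(g_1),\dots,X(g_k))$ with $f\in C_b^\infty(\mathbb R^k)$ and $g_i\in C_c^\infty(\mathbb R^2)$. Put $DF=\sum_i\partial_if\,g_i$.

**Theorem 1.3** We have $\mathcal FC_b^\infty\subset D(\mathcal E)$ and
$$\mathcal E(F,F)=\frac12\int\|DF\|_{L^2(\mathbb R^2)}^2\,d\nu,\qquad F\in\mathcal FC_b^\infty.\tag{1.2}$$
Moreover $\mathcal FC_b^\infty$ is dense in $D(\mathcal E)$. Thus the gradient form (1.2) is closable, and its closure is the quadratic form of $H$.

**Corollary 1.4** The measure $\mu$ is determined by $\nu$. The closure of (1.2) is quasi-regular, and the stationary version of its diffusion is the Euclidean field $(X_t)$.

**Corollary 1.5** There is $C<\infty$ such that $\mathrm{Var}_\nu(F)\le C\int\|DF\|^2d\nu$ for all $F\in\mathcal FC_b^\infty$.

**Remark 1.6** The critical point and the ordered phase are not covered. Theorem 1.3 gives a form core, and we do not prove essential self-adjointness. Rotation invariance of $\mu$ is neither used nor proved.

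Section 2 bounds the lattice two-point function near a Dirichlet boundary. Section 3 uses this bound to approximate conditional expectations by cylinder functions. Theorems 1.1 and 1.2 are proved in Section 4, and Theorem 1.3 and the corollaries in Section 5. The appendices state the known results that we use.

**Notations.** On $\mathbb L$ we write $\int dx=\varepsilon^3\sum_x$, $\phi(f)=\int\phi f$ and $\delta_w=\varepsilon^{-3}1_{\{w\}}$. The lattice Laplacian is $\Delta$, with symbol $-\hat k^2$, where $\hat k_i=\frac2\varepsilon\sin\frac{\varepsilon k_i}2$. Neighbours are denoted by $x\sim y$, and $\langle x\rangle=1+|x|$.

For finite $\Omega\subset\mathbb L$, $G_\Omega$ is the two-point function of the model on $\Omega$ with $\phi=0$ outside $\Omega$. For infinite $\Omega$ it is the increasing limit over finite subsets. Throughout, $\varepsilon$ is small and constants do not depend on it.

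## 2 A uniform estimate

Define
$$b=a_\varepsilon+3\lambda G(0)-6\lambda^2\int G^3,\qquad Jf(x)=6\lambda^2\int G(y)^3\big(f(x)-f(x+y)\big)dy.$$
The logarithmic divergence of the model is absorbed in $J$. Since $-J$ generates a jump process, $-\Delta+J$ obeys the maximum principle.

**Lemma 2.1**

i) $\hat G(k)\le C\langle k\rangle^{-2}$ and $G(x)\le C\min\{(|x|+\varepsilon)^{-1},|x|^{-3}\}$. In particular $\int|y|G(y)^3dy\le C$.

ii) $|b|\le C$, and there is $Q\ge0$ with $\int Q\le C$ such that
$$(-\Delta+J+b)G=\delta_0-\mathcal R,\qquad 0\le\mathcal R\le Q*G.\tag{2.1}$$

iii) Let $\Omega\subset\mathbb L$ and $v=G_\Omega(\cdot,w)$. For $x\in\Omega\setminus\{w\}$,
$$(-\Delta+J)v(x)\le\big[C+3\lambda(G(0)-G_\Omega(x,x))\big]v(x).\tag{2.2}$$

*Proof* By (H1) and (A.4), $\hat G\le\min(C,\hat k^{-2})$. Let $f$ be the uniform probability density on a lattice cube of side comparable to $|x|+\varepsilon$ and of $\ell^1$-diameter at most $|x|_\infty$. By (A.3), $G(x)\le\int f\,(G*f)$. The right side is at most $C\int f^2$ and at most $\int f(-\Delta)^{-1}f$. This gives i).

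For finite $\Omega$ and $x,w\in\Omega$, integration by parts in $\phi(x)$ and (A.7) give
$$\big(-\Delta_x+a_\varepsilon+3\lambda G_\Omega(x,x)\big)G_\Omega(x,w)-6\lambda^2\!\int G_\Omega(x,y)^3G_\Omega(y,w)dy=\delta_w(x)-\mathcal R_\Omega(x,w),\tag{2.3}$$
with
$$0\le\mathcal R_\Omega(x,w)\le Q*G(x-w),\qquad Q=54\lambda^3\,G\cdot(G^2*G^2).$$
By the inequalities of Hölder and Young, $\int Q\le C\|G\|_{L^{5/2}}^5\le C$. By monotone convergence (2.3) extends to infinite $\Omega$. The case $\Omega=\mathbb L$ is (2.1), because $G_{\mathbb L}(x,w)=G(x-w)$ by (A.2).

Integrating (2.1) gives $\chi_\varepsilon^{-1}-\int Q\le b\le\chi_\varepsilon^{-1}$. To bound $\chi_\varepsilon$ from below, let $f$ be the uniform probability density on a cube of small fixed side $\eta$. By (H2),
$$(C\chi_\varepsilon\eta^{-3})^{1/2}\ge\|\phi(f)\|_{L^2}\ge\|\psi(f)\|_{L^2}-C\ge c\eta^{-1/2}-C\ge1.$$
Hence $|b|\le C$. Finally iii) follows from (2.3), since $\mathcal R_\Omega\ge0$ and $0\le G_\Omega\le G$. $\square$

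**Lemma 2.2** Let $B$ be a closed ball and $\Omega=\mathbb L\setminus B$. For $x\in\Omega$,
$$G(0)-G_\Omega(x,x)\le\frac C{\mathrm{dist}(x,B)+\varepsilon}.$$

*Proof* Let $\sigma$ be the reflection in a coordinate plane $P$ through lattice sites. Let $\Lambda$ be finite and $\sigma$-invariant, and let $\Lambda^+$ be its part strictly on one side of $P$. Given $\phi|_P$, the two sides are independent and are mirror images in law. So for $x\in\Lambda^+$, by (A.6),
$$G_\Lambda(x,x)-G_\Lambda(x,\sigma x)=E\,\mathrm{Var}\big(\phi(x)\,\big|\,\phi|_P\big)\le G_{\Lambda^+}(x,x).\tag{2.4}$$

If $\mathrm{dist}(x,B)\le4\varepsilon$, the claim follows from $G(0)\le C/\varepsilon$. Otherwise choose $\ell\in\varepsilon\mathbb N$ between $\frac14\mathrm{dist}(x,B)$ and $\frac12\mathrm{dist}(x,B)$. Let $z$ be the centre of $B$, and choose $s_i=\pm1$ with $s_i(x_i-z_i)\ge0$.

The octant $\mathcal O=\{y:s_i(y_i-x_i)>-\ell\text{ for all }i\}$ misses $B$, because $|y-z|\ge|x-z|-\sqrt3\,\ell$ on it. Apply (2.4) three times, starting from a large cube centred at the apex of $\mathcal O$, and let the cube grow. With (A.1) and Lemma 2.1 we get $G_\Omega(x,x)\ge G_{\mathcal O}(x,x)\ge G(0)-C/\ell$. $\square$

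The next result is a Hopf boundary estimate for the interacting propagator.

**Proposition 2.3** Let $\delta\in(0,1]$, and let $B$ be a closed ball with radius $\delta$ and centre $z$. Suppose that $\Omega\cap B=\emptyset$, that $x\in\Omega$ has a neighbour in $B$, and that $|w-z|\ge2\delta$. Then for $\varepsilon\le\varepsilon_0(\delta)$,
$$G_\Omega(x,w)\le C_\delta\,\varepsilon\,\langle w-z\rangle^{-4}.\tag{2.5}$$
Moreover $G(y)\le Ce^{-c|y|}$ for $|y|\ge1$.

*Proof* **Step 1.** Suppose that $G(y)\le C|y|^{-\beta}$ for $|y|\ge1$, where $\beta\in\{3,4\}$. We prove (2.5) with exponent $\beta$ in place of $4$.

By (A.1) we may take $\Omega=\mathbb L\setminus B$. Put $v=G_\Omega(\cdot,w)$ and $A=\langle w-z\rangle^{-\beta}$. Let $r\le\delta/4$ be a constant to be fixed below, and let $\varepsilon\ll r$. Set
$$d(y)=|y-z|-\delta+2\varepsilon,\qquad s(y)=\min(d(y)_+,r),\qquad h=s-\frac{s^2}{2r}.$$
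Then $h$ is 1-Lipschitz and $s/2\le h\le s$. Lemma 2.1 i) gives $|Jh|\le C$.

Let $N=\{d\le r\}$. On $N$ we have $v\le G(\cdot-w)\le C_\delta A$. Let $\kappa$ be the maximum of $v/h$ on $N\cap\Omega$, attained at $y$. Then $v\le\kappa h$ on all of $N$, since $v=0$ on $B$.

If $d(y)>r/2$, then $\kappa\le4C_\delta A/r$. Suppose instead that $d(y)\le r/2$. Then $h=d-d^2/2r$ at $y$ and at its neighbours. We have $0\le\Delta d(y)\le C/\delta$ and
$$\Delta(d^2)(y)=2d(y)\Delta d(y)+\varepsilon^{-2}\sum_{y'\sim y}(d(y')-d(y))^2\ge1.$$
Therefore $-\Delta h(y)\ge\frac1{2r}-C/\delta$. Since $\kappa h$ touches $v$ from above at $y$,
$$(-\Delta+J)v(y)\ge\kappa(-\Delta+J)h(y)-6\lambda^2\int_{N^c}G(y-y')^3G(y'-w)\,dy'.$$

In this integral $|y-y'|\ge r/2$. Splitting it according to whether $|y'-w|\ge|y-w|/2$, and using $G^3\le C|\cdot|^{-9}$ and (H1), we bound it by $C_{\delta,r}A$.

On the other hand, (2.2) and Lemma 2.2 give
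$$(-\Delta+J)v(y)\le\Big(C+\frac C{d(y)}\Big)\kappa h(y)\le C\kappa.$$
Hence $\kappa(\frac1{2r}-C'_\delta)\le C_{\delta,r}A$, where $C'_\delta$ does not depend on $r$. Fix $r$ with $1/r\ge4C_\delta'$. In both cases $\kappa\le C_\delta A$. As $d(x)\le3\varepsilon$, we obtain $v(x)\le3\kappa\varepsilon$.

**Step 2.** By Lemma 2.1, Step 1 applies with $\beta=3$. Take $\Omega=[-L,L]^3\cap\mathbb L$. Each exterior neighbour of $\Omega$ lies in a closed unit ball that misses $\Omega$. So
$$\varepsilon\sum_{x\in\Omega,\;x'\notin\Omega,\;x\sim x'}G_\Omega(0,x)\le\varepsilon\cdot C(L/\varepsilon)^2\cdot C\varepsilon L^{-3}\le\tfrac12$$
for a large fixed $L$. By (A.2),
$$G(y)\le\tfrac12\max_{|x'|_\infty\le L+1}G(y-x')\qquad\text{for }|y|_\infty\ge L+2.$$
Iteration gives the exponential decay. Step 1 with $\beta=4$ now gives (2.5). $\square$

## 3 Lattice approximation

Put $X^\varepsilon_t(g)=\varepsilon^2\sum_{\mathbf x}\phi(t,\mathbf x)g(\mathbf x)$, with $t$ rounded to $\varepsilon\mathbb Z$. By Lemma 2.1 and (A.4), for $s,t\in\varepsilon\mathbb Z$ and with lattice $L^2$ norms,
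$$\mu_\varepsilon\big(X_t^\varepsilon(g)^2\big)\le C\|g\|^2,\qquad\mu_\varepsilon\big((X^\varepsilon_t(g)-X^\varepsilon_s(g))^2\big)\le|t-s|\,\|g\|^2.\tag{3.1}$$
So sharp-time fields are approximated by smeared fields in $L^2$, uniformly in $\varepsilon$. It follows that $X_t(g)$ exists in $L^2(\mu)$ and is $L^2$-continuous in $t$. It also follows that, along the sequence defining $\mu$, smeared and sharp-time fields converge jointly in law.

We call $K\subset\mathbb R^3$ a *wall*, and $F$ an *admissible* function, in the following two cases. In both, $F$ is a $C_b^\infty$ function of finitely many variables.

(a) $K$ is a union of closed balls of radius $\delta\le1$ with centres in a subset of $\frac\delta4\mathbb Z^3$. The variables of $F$ are $\phi(f_i)$, with $f_i\in C_c^\infty$ supported at distance at least $\delta$ from $K$.

(b) $K=\{x_0\le0\}$. The variables of $F$ are $X_{t_i}(g_i)$ with $t_i>0$. Here we put $\delta=\min(1,\frac12\min_it_i)$.

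We use the same letter $F$ for the lattice version. Constants in this section may depend on $F$ and $\delta$.

Let $S$ be the set of sites of $K$ with a neighbour outside $K$. It is a disjoint union of sets $S_j\subset B(z_j,2)$ with two properties:

- each $S_j$ meets every line in some coordinate direction at most once;
- each unit ball contains at most $C$ of the points $z_j$.

In case (b) we use unit squares. In case (a) we use, for each ball $B$ and each direction $\pm e_i$, the sites $y\in B$ with $y\pm\varepsilon e_i\notin B$. In particular $|S_j|\le C\varepsilon^{-2}$. Define
$$\|\xi\|_S=\varepsilon^2\sum_{y\in S}\langle y\rangle^{-4}|\xi(y)|.$$
The total weight in this norm is bounded, and the weight of $\{|y|>L\}$ is at most $C/L$.

**Lemma 3.1** There is a smooth function $u$ of finitely many variables $\phi(y)$, $y\in S$, such that $|u|\le\|F\|_\infty$,
$$|\partial u/\partial\phi(y)|\le C\varepsilon^2\langle y\rangle^{-4}\quad\text{everywhere},\tag{3.2}$$
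and $|\mu_\varepsilon(FF')-\mu_\varepsilon(uF')|\le C\varepsilon^{3/2}\|F'\|_\infty$ for all bounded functions $F'$ of $\phi|_K$.

*Proof* Let $\Omega=(\mathbb L\setminus K)\cap[-1/\varepsilon,1/\varepsilon]^3$. Let $\tilde u$ be the conditional expectation of $F$ given $\phi$ outside $\Omega$. The conditional law is the model on $\Omega$ in an external field.

We have $|\partial F/\partial\phi(w)|\le\varepsilon^3\bar f(w)$ for a deterministic $\bar f\ge0$ with bounded support and $\int\bar f\le C$. For an exterior neighbour $y$ of $\Omega$, (A.5) and (A.6) give
$$\Big|\frac{\partial\tilde u}{\partial\phi(y)}\Big|=\varepsilon\Big|\sum_{x\in\Omega,\,x\sim y}\mathrm{Cov}\big(F,\phi(x)\,\big|\,\phi|_{\Omega^c}\big)\Big|\le\varepsilon\sum_{x\in\Omega,\,x\sim y}\int G_\Omega(x,w)\bar f(w)\,dw.$$
Each such $y$ lies in a closed ball of radius $\delta$ that misses $\Omega$ and whose centre is at distance at least $2\delta$ from the support of $\bar f$. So Proposition 2.3 gives (3.2) for $\tilde u$.

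Define $u$ by setting the variables outside $S$ equal to zero. There are at most $C\varepsilon^{-4}$ of them, all with $|y|\ge1/\varepsilon$, and $\mu_\varepsilon|\phi(y)|\le C\varepsilon^{-1/2}$. Hence $\mu_\varepsilon|u-\tilde u|\le C\varepsilon^{3/2}$. $\square$

The function $u$ could still depend on microscopic details of the field, which are lost in the limit. We now exclude this.

**Proposition 3.2** For every $\theta>0$ there is a random variable $W$ with $|W|\le\|F\|_\infty$ such that
$$|\mu(FF')-\mu(WF')|\le\theta\|F'\|_\infty\tag{3.3}$$
for all bounded $\mathcal F(\mathrm{int}\,K)$-measurable $F'$.

In case (a), $W$ is $\mathcal F((\partial K)^\theta)$-measurable. In case (b), $W\in\mathcal FC_b^\infty$ is a function of $X_0$, and $|DW(\mathbf x)|\le C\langle\mathbf x\rangle^{-4}$ with $C$ independent of $\theta$.

*Proof* Fix a smooth, even, positive definite probability density supported in the unit ball. We take it on $\mathbb R^3$ in case (a), and on the plane $\{x_0=0\}$ in case (b). Let $\rho_\eta$ be its rescaling to size $\eta\le1$. Let $\rho$ be the probability on $\mathbb L$ obtained by sampling $\rho_\eta$ and normalizing. Then
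$$0\le\hat\rho\le1,\qquad1-\hat\rho(k)\le\eta^2|k|^2.$$
Let $\phi=\psi+\zeta$ be as in (H2), and let $\hat C\le\hat k^{-2}$ be the spectral density of $\psi$.

**Step 1. The free field.** Let $\psi^*$ be an independent centred stationary Gaussian field with spectral density $\hat C(1-\hat\rho^2)$. Put $\bar u(\xi)=Eu(\xi+\psi^*)$. This function also satisfies (3.2). We claim that for every deterministic $\xi$,
$$E|u(\psi+\xi)-\bar u(\rho*\psi+\xi)|^2\le C\eta.\tag{3.4}$$

Let $\psi_1,\psi_2,\psi_2'$ be independent centred Gaussian fields with spectral densities $\hat C\hat\rho$, $\hat C(1-\hat\rho)$ and $\hat C(1-\hat\rho)$. Comparing covariances shows that $(\psi,\rho*\psi+\psi^*)$ has the law of $(\psi_1+\psi_2,\psi_1+\psi_2')$. By Jensen's inequality and the Gaussian Poincaré inequality, the left side of (3.4) is at most
$$2E\,\mathrm{Var}\big(u(\psi_1+\psi_2+\xi)\mid\psi_1\big)\le2\sup_q\mathrm{Var}\Big(\sum_{y\in S}q_y\psi_2(y)\Big).$$
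The supremum is over deterministic $q$ with $|q_y|\le C\varepsilon^2\langle y\rangle^{-4}$.

Suppose that $S_j$ meets each line in direction $i$ at most once. For each fixed $k_i$, Plancherel's identity in the other two variables gives
$$\int\Big|\sum_{y\in S_j}q_ye^{-ik\cdot y}\Big|^2\frac{dk_\perp}{(2\pi)^2}=\varepsilon^{-2}\sum_{y\in S_j}q_y^2\le C\langle z_j\rangle^{-8}.$$
Also $\hat C(1-\hat\rho)\le C\min(\eta^2,k_i^{-2})$, and the integral of this bound over $k_i$ is $C\eta$. So the sum over $S_j$ has standard deviation at most $C\eta^{1/2}\langle z_j\rangle^{-4}$. Summing over $j$ proves (3.4).

**Step 2. The remainder.** By (H2), $E\|\zeta-\rho*\zeta\|_S\le C\eta^{1/4}$. Also by (H2), there is a random field $\zeta'$ with $E\|\zeta-\zeta'\|_S\le\theta$ that takes at most $N_\theta$ values, where $N_\theta$ does not depend on $\varepsilon$.

To construct $\zeta'$, replace $\zeta$ by zero outside a large cube. Inside, replace it on each cube of a fine dyadic grid by its value at one corner. Then round these finitely many numbers to a finite set.

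Apply (3.4) to each possible value of $\zeta'$, and use that $u$ and $\bar u$ are Lipschitz for $\|\cdot\|_S$. This gives
$$E|u(\phi)-\bar u(\rho*\phi)|\le C\big(N_\theta\eta^{1/2}+\theta+\eta^{1/4}\big).$$
Fix $\eta\le\theta/10$ so small that the right side is at most $C\theta$.

**Step 3. The limit.** Put $\xi=\rho*\phi$. By (H1) and (3.1),
$$E\xi(y)^2\le C_\eta,\qquad E(\xi(y)-\xi(y'))^2\le C_\eta|y-y'|^2.$$
In case (b) we use these bounds only for $y,y'$ in the plane.

Let $Q_1,\dots,Q_M$ be the dyadic cubes of side $\eta'\le\eta$ that lie in a large ball and come within $\eta$ of $\partial K$. In case (b) take dyadic squares in the plane instead. Let $y_l$ be a corner of $Q_l$, and put
$$w_\varepsilon(s_1,\dots,s_M)=\bar u\Big(\sum_ls_l1_{Q_l}\Big).$$
If $\eta'$ is small and the ball is large, independently of $\varepsilon$, then
$$E|\bar u(\xi)-w_\varepsilon(\xi(y_1),\dots,\xi(y_M))|\le\theta.$$
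Moreover
$$|w_\varepsilon|\le\|F\|_\infty,\qquad|\partial_lw_\varepsilon|\le C\varepsilon^2\sum_{y\in S\cap Q_l}\langle y\rangle^{-4}.\tag{3.5}$$

By the Arzelà–Ascoli theorem, $w_\varepsilon$ converges locally uniformly along a subsequence. Mollify the limit to get $w\in C_b^\infty$ within $\theta$ of it; this preserves its bounds. Let $W$ be $w$ evaluated at the limits in law of the $\xi(y_l)$. These are $\phi(\rho_\eta(\cdot-y_l))$ in case (a), and $X_0(\rho_\eta(\cdot-y_l))$ in case (b).

Passing to the limit in Lemma 3.1 gives (3.3), with $C\theta$ in place of $\theta$, for bounded continuous cylinder functions $F'$ supported in $\mathrm{int}\,K$. It extends to all bounded measurable $F'$ by approximation. Since $C$ does not depend on $\theta$, we may rename $\theta$.

The measurability of $W$ follows from its construction. In case (b), (3.5) gives
$$|DW(\mathbf x)|\le C\sum_l\eta'^2\langle y_l\rangle^{-4}\rho_\eta(\mathbf x-y_l)\le C\langle\mathbf x\rangle^{-4}.\qquad\square$$

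## 4 Existence of the Dirichlet form

*Proof of Theorem 1.1* We may assume that $\partial O\ne\emptyset$. By density we may also assume that $F$ is a smooth cylinder function with test functions in $C_c^\infty(O)$.

Let $K_\delta$ be the union of the closed balls of radius $\delta$ whose centres $z\in\frac\delta4\mathbb Z^3$ satisfy $\mathrm{dist}(z,O^c)\le\delta/2$. Then
$$(O^c)^{\delta/4}\subset K_\delta\subset\{\mathrm{dist}(\cdot,O^c)\le3\delta/2\}.$$
So $\partial K_\delta$ lies within $3\delta/2$ of $\partial O$, and $F$ is admissible for small $\delta$.

Let $W_\delta$ be given by Proposition 3.2 with $\theta=\delta/2$. It is $\mathcal F((\partial O)^{2\delta})$-measurable and bounded by $\|F\|_\infty$. Let $W$ be a weak limit point of $W_\delta$ in $L^2(\mu)$ as $\delta\to0$. Closed subspaces are weakly closed, so $W$ is $\mathcal F_+(\partial O)$-measurable.

By (3.3), $\mu(FF')=\mu(WF')$ for every bounded $\mathcal F_+(O^c)$-measurable $F'$. Since $\mathcal F_+(\partial O)\subset\mathcal F_+(O^c)$, both conditional expectations in the theorem equal $W$. $\square$

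*Proof of Theorem 1.2* By $L^2$-continuity, $\mathcal F(\{x_0<0\})$ is generated by the $X_t$ with $t\le0$, and $\mathcal F(\{x_0>0\})$ by the $X_t$ with $t>0$. For $F$ as in case (b), (3.3) reads
$$\big\|\mu(F\mid X_t,\,t\le0)-W\big\|_{L^1}\le\theta.\tag{4.1}$$
Here $W$ is a function of $X_0$ and $\theta$ is arbitrary. So the conditional expectation is $\sigma(X_0)$-measurable.

The measure $\mu$ is invariant under translations and under the time reflection $\Theta$. Hence $X$ is a stationary reversible Markov process. The operators $P_tF(X_0)=\mu(F(X_t)\mid X_0)$ form a symmetric Markov semigroup on $L^2(\nu)$. It is strongly continuous by (3.1), and so it is associated with a Dirichlet form [MR92, Chapter I].

For $F\in L^2(\mathcal F(\{x_0>0\}))$ the Markov property gives
$$\mu(F\,\Theta F)=\|\mu(F\mid X_0)\|_{L^2}^2.$$
Thus $F\mapsto\mu(F\mid X_0)$ induces a unitary map from the Osterwalder–Schrader space onto $L^2(\nu)$. It turns time translation into $P_t$. $\square$

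## 5 Identification of the Dirichlet form

As in [ZZ17], we compute the form from the quadratic variation of the coordinates. We first show that no energy is lost at the lattice scale.

**Lemma 5.1** For $g\in C_c^\infty(\mathbb R^2)$ and $t>0$,
$$\big|\mu\big((X_t(g)-X_0(g))^2\big)-t\|g\|^2\big|\le C_g\,t^{3/2}.$$

*Proof* We work on the lattice, with $t\in\varepsilon\mathbb N$ and $k=(k_0,p)$. The function $e_t(k_0)=|e^{ik_0t}-1|^2/\hat k_0^2$ satisfies $\int e_t\,dk_0=2\pi t$ and $\|e_t\|_{L^2}\le Ct^{3/2}$. Therefore
$$t\|g\|^2-\mu_\varepsilon\big((X^\varepsilon_t(g)-X^\varepsilon_0(g))^2\big)=\int e_t(k_0)\big(1-\hat k_0^2\hat G(k)\big)|\hat g(p)|^2\frac{dk}{(2\pi)^3}.\tag{5.1}$$

By (2.1),
$$1-\hat k_0^2\hat G=(\hat p^2+b+\hat J)\hat G+\hat{\mathcal R}.$$
Lemma 2.1 gives $0\le\hat J(k)\le C|k|$. So the first term on the right is at most $C\langle p\rangle^2\langle k_0\rangle^{-1}$ in absolute value.

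The second term is the Fourier transform in $x_0$ of a function bounded by $\int Q*G(x_0,\mathbf x)\,d\mathbf x$. Its $L^2(dk_0)$ norm is therefore at most $C\|\hat G(\cdot,0)\|_{L^2}\le C$.

By the Cauchy–Schwarz inequality in $k_0$, (5.1) is at most $Ct^{3/2}\int\langle p\rangle^2|\hat g|^2dp$ in absolute value. The increments are uniformly sub-Gaussian by (A.4), so the estimate passes to the limit. $\square$

**Lemma 5.2** Fix $T>0$, and put $t=T/n$ and $\xi_i=X_{(i+1)t}(g)-X_{it}(g)$. Then $V_n=\sum_{i<n}\xi_i^2$ converges to $T\|g\|^2$ in $L^1(\mu)$. Moreover $\mu(\xi_i^4)\le C_gt^2$.

*Proof* Apply (A.4) to a step function of time multiplied by $g$, and pass to the limit. For all real $\alpha_i$,
$$\mu\Big(\exp\sum_i\alpha_i\xi_i\Big)\le\exp\Big(\frac t2\|g\|^2\sum_i\alpha_i^2\Big).$$
This gives the fourth moment bound.

Now average over independent centred Gaussian $\alpha_i$ of variance $\gamma$. For large $n$ we get
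$$\mu(e^{\gamma V_n/2})\le(1-\gamma t\|g\|^2)^{-n/2}\longrightarrow e^{\gamma T\|g\|^2/2}.$$
Hence $\limsup_n\mu((V_n-T\|g\|^2)_+)\le2/\gamma$ for every $\gamma>0$. By Lemma 5.1, $\mu(V_n)\to T\|g\|^2$. Together these give convergence in $L^1$. $\square$

*Proof of Theorem 1.3* **Step 1. The form on cylinder functions.** Let $\Phi\in\mathcal FC_b^\infty$. By (3.1), $\|\Phi(X_s)-\Phi(X_0)\|_{L^2}\le C\sqrt s$. In the notation of Lemma 5.2, stationarity and the Cauchy–Schwarz inequality give
$$\frac1t\mu\big(\Phi(X_0)\xi_0^2\big)=\frac1T\sum_{i<n}\mu\big(\Phi(X_{it})\xi_i^2\big)=\frac1T\mu\big(\Phi(X_0)V_n\big)+O(\sqrt T).$$
Take $t$ and $T$ to be powers of $2$. Let first $t\to0$ and then $T\to0$. The left side converges to $\|g\|^2\nu(\Phi)$. By polarization,
$$\frac1t\mu\Big(\Phi(X_0)\big(X_t(g)-X_0(g)\big)\big(X_t(g')-X_0(g')\big)\Big)\longrightarrow(g,g')_{L^2}\,\nu(\Phi).$$

For $F\in\mathcal FC_b^\infty$, Taylor's formula and the fourth moment bound now yield
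$$\frac1t(F,F-P_tF)_{L^2(\nu)}=\frac1{2t}\mu\big((F(X_t)-F(X_0))^2\big)\longrightarrow\frac12\int\|DF\|^2d\nu$$
along powers of $2$. The left side is monotone in $t$. Hence $F\in D(\mathcal E)$ and (1.2) holds. The gradient form has the closed extension $\mathcal E$, so it is closable.

**Step 2. The domain.** Let $D_0$ be the closure of $\mathcal FC_b^\infty$ in $D(\mathcal E)$. Fix $F\in\mathcal FC_b^\infty$ and $t>0$, and apply Proposition 3.2 to $F(X_t)$ with $\theta=1/n$.

By (4.1) we obtain uniformly bounded $W_n\in\mathcal FC_b^\infty$ with $W_n\to P_tF$ in $L^1(\nu)$, and hence in $L^2(\nu)$. By Step 1 and the gradient bound in Proposition 3.2,
$$\sup_n\mathcal E(W_n,W_n)\le C\int_{\mathbb R^2}\langle\mathbf x\rangle^{-8}d\mathbf x<\infty.$$
A subsequence converges weakly in the Hilbert space $D_0$, and its limit must be $P_tF$. Thus $P_tF\in D_0$.

The operator $P_t$ is bounded from $L^2(\nu)$ to $D(\mathcal E)$, and $\mathcal FC_b^\infty$ is dense in $L^2(\nu)$. So $P_tL^2(\nu)\subset D_0$. For $F\in D(\mathcal E)$ we have $P_tF\to F$ in $D(\mathcal E)$ as $t\to0$. Therefore $D_0=D(\mathcal E)$. $\square$

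*Proof of Corollary 1.4* By Theorem 1.3, $\nu$ determines $\mathcal E$ and hence $P_t$. By Theorem 1.2 it then determines the law of $X$, which is $\mu$.

Choose a separable Hilbert space $E$ of distributions such that the embedding $L^2(\mathbb R^2)\subset E$ is dense and Hilbert–Schmidt, and such that $C_c^\infty$ is dense in $E^*$. By (3.1), $\nu(E)=1$, and cylinder functions built from $E^*$ give the same closure.

Closures of gradient forms on $E$ are quasi-regular and have associated diffusions [MR92, Chapters IV and V]. Started from $\nu$, this diffusion has the same finite-dimensional distributions as $X$, because it has the same semigroup. $\square$

*Proof of Corollary 1.5* Let $F\in\mathcal FC_b^\infty$. By (A.5) and the exponential decay in Proposition 2.3,
$$\mathrm{Cov}_\mu\big(F(X_0),F(X_t)\big)\le C_Fe^{-ct},\qquad t\ge2,$$
with $c>0$ independent of $F$. So the spectral measure of $F-\nu(F)$ for $H$ is carried by $[c,\infty)$. Now use (1.2). $\square$

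## Appendix A: Correlation inequalities

The following results hold for the lattice $\phi^4$ model with $\lambda>0$ and any real $a_\varepsilon$.

**(A.1)** *Griffiths* [GJ87]. If $\Omega\subset\Omega'$, then $0\le G_\Omega(x,y)\le G_{\Omega'}(x,y)\le G(x-y)$.

**(A.2)** *Simon–Lieb* [Lie80, BFS82]. For finite $\Omega$ and $w\in\Omega$,
$$G(w-y)\le G_\Omega(w,y)+\varepsilon\sum_{x\in\Omega,\;x'\notin\Omega,\;x\sim x'}G_\Omega(w,x)G(x'-y).$$
Since $G$ is summable by (H1), this implies $G_{\mathbb L}(w,y)=G(w-y)$.

**(A.3)** *Messager–Miracle-Solé* [MM77, Heg77]. If $|y|_1\le|x|_\infty$, then $G(x)\le G(y)$.

**(A.4)** *Gaussian domination* [FSS76]. For finitely supported $h_0,h_1,h_2$,
$$\mu_\varepsilon\Big(\exp\sum_i\int h_i\,\nabla_{\varepsilon,i}\phi\Big)\le\exp\Big(\frac12\sum_i\int h_i^2\Big).$$
In particular $\hat G(k)\le\hat k^{-2}$.

**(A.5)** *FKG*, in the form used in [New80]. Suppose that $|\partial F_i/\partial\phi(x)|\le\varepsilon^3\bar f_i(x)$ for $i=1,2$. Then $\phi(\bar f_i)\pm F_i$ are increasing. Hence, under $\mu_\varepsilon$ and in finite volume with any external field,
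$$|\mathrm{Cov}(F_1,F_2)|\le\mathrm{Cov}\big(\phi(\bar f_1),\phi(\bar f_2)\big).$$

**(A.6)** *Ding–Song–Sun* [DSS23, Corollary 1.3 and Remark 1.5]. For the model on a finite set $\Omega$ in an arbitrary external field, and so with arbitrary boundary values,
$$\mathrm{Cov}(\phi(x),\phi(y))\le G_\Omega(x,y).$$
Bauerschmidt and Dagallier [BD24] combined this inequality with (A.7) to prove log-Sobolev inequalities. We borrow that combination from them.

**(A.7)** *Skeleton inequalities* [BFS83a, BFS83]. Let $U_\Omega$ be the connected four-point function on a finite set $\Omega$. Then
$$\begin{aligned}0&\le U_\Omega(x,x,x,w)+6\lambda\int G_\Omega(x,y)^3G_\Omega(y,w)\,dy\\&\le54\lambda^2\iint G_\Omega(x,y)^2G_\Omega(y,y')^2G_\Omega(x,y')G_\Omega(y',w)\,dy\,dy'.\end{aligned}$$

## Appendix B: The hypotheses (H1) and (H2)

Let $C_\varepsilon$ be the kernel of $(1-\Delta)^{-1}$. The usual choice of counterterms is
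$$a_\varepsilon=m^2-3\lambda C_\varepsilon(0)+6\lambda^2\int C_\varepsilon^3.$$
The conventions of the papers cited here differ from it by a bounded shift of $m^2$ and a constant rescaling of the field.

By Griffiths' inequality, $\chi_\varepsilon$ decreases in $m^2$. It is bounded uniformly in $\varepsilon$ for weak coupling [BFS83], and for every $\lambda$ when $m^2$ is large [BD24]. So (H1) holds above a finite threshold, which is the critical value $m_c^2(\lambda)$.

For (H2) we use the tightness estimate of Gubinelli and Hofmanová [GH21, Section 4]. Let $(\phi,\psi)$ be a jointly stationary solution of the periodic lattice Langevin equations for the interacting and the free field, driven by the same noise. For all $\lambda>0$, $m^2\in\mathbb R$ and $\alpha<1/2$ they prove
$$E\|\phi-\psi\|^2_{H^\alpha(\varpi)}\le C$$
at a fixed time, uniformly in the mesh and the period. Here $H^\alpha(\varpi)$ is the lattice Sobolev space with a fixed polynomial weight $\varpi$.

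Translates of a jointly stationary solution are again jointly stationary solutions. We may therefore average over translations and take the pair to be translation invariant. With $\alpha>1/4$ the estimate then gives the two bounds in (H2). They persist as the period tends to infinity at fixed $\varepsilon$.
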